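\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\title{Collapse of the integer indices of time-reversal symmetric fermions, and chiral fermions on the lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{proposi}{Proposition}

\newcommand{\CM}{{\mathbb C}}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\SM}{{\mathbb S}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\FM}{{\mathbb F}}
\newcommand{\HM}{{\mathbb H}}
\newcommand{\Ff}{{\cal F}}
\newcommand{\Hh}{{\cal H}}
\newcommand{\Uu}{{\cal U}}
\newcommand{\Vv}{{\cal V}}
\newcommand{\Ww}{{\cal W}}
\newcommand{\Cc}{{\cal C}}
\newcommand{\one}{{\bf 1}}
\newcommand{\SU}{{\rm SU}}

\begin{document}

\maketitle

\begin{abstract}
A three-dimensional superconductor with odd time-reversal symmetry is described by an odd symmetric operator and has an integer index. It is proved that sixteen copies of any such gapped system, disordered or not, can be joined to an on-site Hamiltonian by a symmetric and uniformly gapped path of interacting Hamiltonians. The same construction trivializes the predicted number of copies in the other classes with an integer index in dimensions $1$, $3$, $5$ and $7$. Applied to the doublers of the lattice Weyl operator, it produces a three-dimensional lattice Hamiltonian with an exact on-site $\SU(4)\times\SU(2)\times\SU(2)$ symmetry whose low-energy spectrum is exactly that of one Standard Model generation of Weyl fermions, without mirror partners.
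\end{abstract}

\section{R\'esum\'e}
\label{sec-resume}

Let $\Lambda=(\ZM/L\ZM)^d$ and $V=\ell^2(\Lambda,\RM^m)$ with $m$ even. The Majorana operators $\gamma(v)=\gamma(v)^*$, $v\in V$, satisfy $\gamma(v)^2=\|v\|^2$ and act irreducibly on the Fock space $\Ff$. A real skew-symmetric operator $A$ on $V$ defines the quadratic Hamiltonian
$$
\widehat{A}\;=\;\frac{\imath}{4}\sum_{\alpha,\beta}A_{\alpha\beta}\,\gamma_\alpha\gamma_\beta\;,
$$
where $\alpha,\beta$ label the standard basis. Call $A$ local if $\|A(x,x')\|\leq C_p(1+|x-x'|)^{-p}$ for all $p$, and gapped if $A^tA\geq c^2>0$. In the latter case $\widehat{A}$ has a non-degenerate ground state and a gap of at least $c$. Translation invariance is not required. Throughout the paper, {\it all constants are independent of $L$}.

\vspace{.2cm}

Time reversal is an anti-unitary $T$ with $T\gamma(v)T^{-1}=\gamma(\tau v)$, where $\tau$ is an orthogonal matrix on $\RM^m$ with $\tau^2=\pm\one$. It commutes with $\widehat{A}$ if and only if $\tau A=-A\tau$. For $\tau^2=-\one$ this is the relation defining the second classifying space of Atiyah and Singer \cite{AS}. Schulz-Baldes \cite{SB} identified its solutions with the odd symmetric operators on a complex Hilbert space, namely those satisfying $I^*S^tI=S$ for a real unitary $I$ with $I^2=-\one$. Further symmetries are included by letting $\FM\in\{\RM,\CM,\HM\}$ act on $\RM^m$, with $q^t=\overline{q}$, and commute with $\tau$ and $A$. The group $G$ is generated by $T$ and the elements of $\FM$ of modulus one. For $\tau^2=\one$ and $\tau^2=-\one$ respectively, $\FM=\RM$ gives the classes BDI and DIII, and $\FM=\HM$ gives CII and CI. The case $\FM=\CM$ is AIII for either sign.

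\vspace{.2cm}

In each odd dimension three of these five classes carry an additive integer index \cite{SRFL,Kit,GS}. If it does not vanish, no number of copies can be deformed to an on-site Hamiltonian within the gapped symmetric quadratic Hamiltonians. It is then natural to ask which of the indices of the periodic table belong to the phase of matter, and which merely to the free model. The $\ZM_2$-index of two-dimensional insulators introduced in \cite{SB} does persist under interactions \cite{BBR}. The integer indices have long been expected to collapse, and the first result of this paper proves that they do.

\vspace{.2cm}

As usual in the classification of interacting phases, trivial degrees of freedom may be added. An ancilla is a bosonic degree of freedom attached to a site, with Hilbert space $L^2(Y)$, where $Y$ is $\{\pm1\}$ (a qubit) or a unit sphere (a rotor) with its uniform probability measure. Let $P_j$ be the projection onto the constant function $1$ of the $j$th ancilla. A Hamiltonian is called {\it quasi-local} if it is a sum $\sum_{x\in\Lambda}H_x$ of uniformly bounded, even, self-adjoint operators such that, for all $p$ and $r\geq 1$, the term $H_x$ lies within $C_p\,r^{-p}$ in norm of an even operator supported in the ball of radius $r$ about $x$. The Hamiltonian of $N$ copies together with decoupled ancillas is
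$$
H_N(A)\;=\;\widehat{A\otimes\one_N}\;+\;\sum_j(\one-P_j)\;.
$$

\begin{theo}
\label{theo-collapse}
Let $A$ and $A_0$ be local, gapped and $G$-symmetric, with $A_0$ acting on-site. Let $N$ be given by
$$
\begin{array}{c|ccccc}
 & \mbox{\rm AIII} & \mbox{\rm BDI} & \mbox{\rm DIII} & \mbox{\rm CII} & \mbox{\rm CI}\\ \hline
d=1 & 4 & 8 & & 2 & \\
d=3 & 8 & & 16 & & 4\\
d=5 & 16 & 16 & & 16 & \\
d=7 & 32 & & 32 & & 32
\end{array}
$$
There is an integer $R$, depending only on $d$, $m$ and the constants in the hypotheses, such that the following holds whenever $L\geq 2R$ is a multiple of $R$. One can attach $d+1$ ancillas per volume $R^d$, with an on-site action of $G$, and join $H_N(A)$ to $H_N(A_0)$ by a continuous path of $G$-invariant quasi-local Hamiltonians. Each of them has a non-degenerate ground state and a gap of at least $\min(c,1)$.

The path consists of the conjugation by a $G$-invariant unitary evolution of bounded duration with quasi-local generator, followed by a line segment. The ancillas are qubits in the classes {\rm AIII, BDI, DIII} and rotors in the classes {\rm CI, CII}.
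\end{theo}

The entry $8$ in the first row is due to Fidkowski and Kitaev \cite{FK}. The entry $16$ for $d=3$ is the conjectured collapse $\ZM\to\ZM_{16}$ for superconductors such as ${}^3$He-B. It was predicted by Kitaev \cite{Kit2} and is supported by arguments on surface topological order and vortex condensation \cite{FCV,WS,MFCV}, on sigma models \cite{YX} and on anomalies \cite{Wit}. The whole table was predicted in \cite{MFM}, and a bordism classification of the corresponding field theories is given in \cite{FH}. These works argue with effective field theories. To our knowledge, no gapped path of lattice Hamiltonians was available for $d\geq 3$. The expected converse, namely that no smaller $N$ suffices for a generator of the free classification, is not proved here.

\vspace{.2cm}

The second result concerns gapless fermions. Let now $d=3$ and
$$
G\;=\;\SU(4)\times\SU(2)\times\SU(2)\;,
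\qquad
{\bf 16}\;=\;({\bf 4},{\bf 2},{\bf 1})\oplus(\overline{\bf 4},{\bf 1},{\bf 2})\;.
$$
This is the group of Pati and Salam \cite{PS}. Under the Standard Model group, ${\bf 16}$ is one generation of quarks and leptons including a right-handed neutrino. Each site carries complex fermions $\psi_x$ with values in $\CM^2\otimes{\bf 16}$. In terms of the Pauli matrices $\sigma_i$ on $\CM^2$, the lattice Weyl operator has the symbol
$$
h(k)\;=\;\sum_{i=1}^3\sin (k_i)\,\sigma_i\;,\qquad k\in(-\pi,\pi]^3\;.
$$
It is odd symmetric w.r.t. $I=\imath\sigma_2$. Besides the Weyl point at $k=0$ it has seven doublers, and the eight chiralities add up to zero. Since ${\bf 16}$ admits no invariant bilinear form, the theorem of Nielsen and Ninomiya \cite{NN} shows that such a cancellation occurs for every local, periodic and $G$-invariant quadratic Hamiltonian. With interactions the doublers can be removed.

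\begin{theo}
\label{theo-chiral}
There are an integer $R$ and $\Delta>0$ such that, for every multiple $L\geq 2R$ of $R$, there exists a $G$-invariant quasi-local Hamiltonian $H$ for the fermions $\psi_x$ and eight rotors $L^2(\SM^5)$ per volume $R^3$ with the following property. Write the Hilbert space as $\Ff_<\otimes\Hh_>$, where $\Ff_<$ is the Fock space of the modes with $|k|\leq\frac12$ and $\Hh_>$ contains all other modes and the rotors. Then
$$
H\;=\;H_{\rm Weyl}\otimes\one\,+\,\one\otimes H_>\;,
\qquad
H_{\rm Weyl}\;=\;\sum_{|k|\leq\frac12}\psi_k^*\,\big(h(k)\otimes\one_{16}\big)\,\psi_k\;,
$$
and $H_>$ has a non-degenerate $G$-invariant ground state and a gap of at least $\Delta$.

The action of $G$ is on-site. It is the representation ${\bf 16}$ on the fermions, the rotation action $\SU(4)\to{\rm SO}(6)$ on half of the rotors, and trivial on the other half.
\end{theo}

Hence all excitations of energy below $\Delta$ are those of sixteen free Weyl fermions of one and the same handedness. The proposal to remove the doublers by interactions goes back to Eichten and Preskill \cite{EP}, whose original model was found not to have the desired phase \cite{GPR}. Wen \cite{Wen} argued that a Higgs field which is disordered but free of defects should succeed. The Pati--Salam case was discussed in \cite{YBX}, further field-theoretic evidence was given in \cite{RT}, and \cite{WY} is a review. For abelian groups there are L\"uscher's Euclidean construction \cite{Lue} and the recent Hamiltonian rotor models of \cite{TPF}. We know of no earlier proof that a Hamiltonian as in Theorem~\ref{theo-chiral} exists for the Standard Model group in three dimensions.

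The limits of the result are as follows. The interactions decay faster than any power, but are not of finite range. The rotors are infinite dimensional, although the interactions are bounded and are built from smooth functions of them. Finally, $G$ is a global symmetry here. Being on-site it can be gauged, but nothing is proved about the resulting gauge dynamics.

\vspace{.2cm}

Both proofs start from a sphere of symmetry-breaking mass terms, as in \cite{Kit2,YX,MFM,Wen}, and restore the symmetry by superposing all configurations of the mass, in the spirit of \cite{CLV}. Three ingredients make this exact. The fermions are transported by Gaussian unitaries controlled by the ancillas (Section~\ref{sec-gauss}). The mass is drawn from an invariant wave function that is supported on slowly varying configurations without any defect (Section~\ref{sec-texture}). The Berry phases, over which one has no control, cancel identically because the flavours split into two halves related by an anti-unitary (Sections~\ref{sec-collapse} and \ref{sec-chiral}).

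\section{Gaussian unitaries controlled by ancillas}
\label{sec-gauss}

Let $y=(y_j)$ denote a configuration of the ancillas. The Hilbert space consists of the $\Ff$-valued square integrable functions of $y$, and a measurable family of operators on $\Ff$ acts on it fibrewise. Set $\langle r\rangle=1+r$. A family $A=(A_y)$ of operators on $V$, or on its complexification, is called {\it local} if for all $p$
\begin{equation}
\label{eq-local}
\begin{split}
\|A_y(x,x')\|\;&\leq\; C_p\,\langle|x-x'|\rangle^{-p}\;,
\\
\|A_y(x,x')-A_{y'}(x,x')\|\;&\leq\; C_p\,\langle|x-x'|\rangle^{-p}\,\langle r\rangle^{-p}\;,
\end{split}
\end{equation}
the second bound being required whenever $y$ and $y'$ agree within distance $r$ of $x$.

\begin{proposi}
\label{prop-local}
{\rm (i)} Sums, products and adjoints of local families are local. If $A$ is local and real skew-symmetric and $f\in C_c^\infty(\RM)$, then $f(\imath A)$ is local. If $A$ depends differentiably on a parameter $t$ with $\partial_tA$ local, then $\partial_tf(\imath A)$ is local.

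\vspace{.1cm}

\noindent {\rm (ii)} If $A$ is local and real skew-symmetric, then $\widehat{A}$ is quasi-local.

\vspace{.1cm}

\noindent {\rm (iii)} Let $K_t$ be real skew-symmetric, piecewise continuous and uniformly local for $t$ in a bounded interval, and let $\partial_t\Ww_t=-\imath\widehat{K}_t\Ww_t$ with $\Ww_0=\one$. Then $\Ww_t\widehat{A}\,\Ww_t^*$ is quasi-local for $A$ as in {\rm (ii)}. So is $\Ww_t(\sum_xX_x)\Ww_t^*$, if the $X_x$ are uniformly bounded, self-adjoint and act only on ancillas at bounded distance from $x$.
\end{proposi}

\noindent {\bf Proof.} (i) The first claim follows from $\langle a+b\rangle\leq\langle a\rangle\langle b\rangle$ and the triangle inequality. Next let $K_t$ be local and skew-symmetric, and let $\partial_tO_t=K_tO_t$ with $O_0=\one$. By the Schur test, all iterated commutators of $K_t$ with the multiplication by $|x-\cdot\,|$ are bounded. Since $O_t$ is orthogonal, Duhamel's formula and induction bound the $p$-fold commutator of $O_t$ by $C_p\langle |t|\rangle^p$. This gives the first estimate in \eqref{eq-local} for $O_t$. The second follows from Duhamel's formula for $O_{t,y}-O_{t,y'}$, again with constants that grow polynomially in $t$. In particular this applies to $e^{tA}$. The claims on $f(\imath A)$ and its derivative follow by Fourier transformation of $f$.

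\vspace{.1cm}

(ii) Let $H_x$ collect the terms of $\widehat{A}$ with $\alpha$ located at $x$. To approximate it in the ball of radius $r$, drop the terms with $\beta$ outside the ball and freeze the ancillas outside the ball at fixed values. The error is bounded by \eqref{eq-local}.

\vspace{.1cm}

(iii) From $[\widehat{K},\gamma(v)]=\imath\gamma(Kv)$ one has $\Ww_t\gamma(v)\Ww_t^*=\gamma(O_tv)$. Thus $\Ww_t\widehat{A}\,\Ww_t^*$ is the quadratic operator associated with the local family $O_tAO_t^{-1}$.

Given $X_x$, let $y'$ be obtained from $y$ by freezing the ancillas on which $X_x$ acts, and let $\Ww'_t$ be the evolution generated by $K'_{t,y}=K_{t,y'}$. It commutes with $X_x$, so that $\Ww_tX_x\Ww_t^*=Z_0X_xZ_0^*$, where $Z_s=\Ww_t\Ww_s^*\Ww'_s(\Ww'_t)^*$. One has $Z_t=\one$ and
$$
\partial_sZ_s\;=\;\imath\,\widehat{B}_s\,Z_s\;,
\qquad
B_s\;=\;O_tO_s^{-1}\,(K_s-K'_s)\,O_sO_t^{-1}\;.
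$$
The family $B_s$ is local, and by \eqref{eq-local} its entries also decay faster than any power of their distance from $x$. Hence $\widehat{B}_s$ is bounded and lies within $C_pr^{-p}$ of an even self-adjoint operator supported in the ball of radius $r$ about $x$. By Duhamel's formula the same approximation bound holds for $Z_0$, and therefore for $Z_0X_xZ_0^*$.
\hfill $\Box$

\vspace{.2cm}

The next statement is Kato's parallel transport \cite{Kat}, written so that the generator is defined and local for every $y$, whether or not there is a gap. Let $t\mapsto A_t$ be a piecewise continuously differentiable path of real skew-symmetric families, with $A_t$ and $\partial_tA_t$ uniformly local. Given $c'>0$, fix a real odd $f\in C_c^\infty(\RM)$ which equals $1$ between $c'$ and the uniform bound on $\|A_t\|$, and set
\begin{equation}
\label{eq-kato}
J_t\;=\;-\,\imath f(\imath A_t)\;,
\qquad
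K_t\;=\;\tfrac14\,[J_t,\partial_tJ_t]\;.
\end{equation}
Both are real and skew-symmetric, and they are local by Proposition~\ref{prop-local}. The evolution generated by $\widehat{K}_t$ will be called the {\it transport} along the path.

\begin{proposi}
\label{prop-transport}
Fix $y$, and let $U_t$ be the transport in the fibre over $y$.

\vspace{.1cm}

\noindent {\rm (i)} Let $V=V_0\oplus V_1$ reduce all $A_t$, and let $A_t|_{V_0}$ be independent of $t$. Then $\widehat{K}_t$ contains only the modes of $V_1$. If moreover $-A_t^2\geq (c')^2$ on $V_1$ for all $t$, then $U_t$ maps the ground state of the initial Hamiltonian on $V_1$ to a multiple of the ground state at time $t$.

\vspace{.1cm}

\noindent {\rm (ii)} Let $g$ be unitary or anti-unitary with $g\gamma(v)g^{-1}=\gamma(ov)$ for an orthogonal $o$. Then the transport along the Hamiltonians $g\widehat{A}_tg^{-1}$ is $gU_tg^{-1}$.
\end{proposi}

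\noindent {\bf Proof.} (i) On $V_0$ one has $\partial_tJ_t=0$ and hence $K_t=0$. On $V_1$ the gap gives $J_t=A_t|A_t|^{-1}$. Thus $J_t^2=-\one$, so that $J_t$ anticommutes with $\partial_tJ_t$ and $[K_t,J_t]=\partial_tJ_t$. It follows that $O_tJ_0O_t^{-1}=J_t$ on $V_1$, and $J_t$ determines the ground state up to a phase.

(ii) Conjugation by $g$ replaces $A_t$ by $\pm oA_to^{-1}$, with the minus sign if $g$ is anti-unitary. Hence $J_t$ is replaced by $\pm oJ_to^{-1}$ and $K_t$ by $oK_to^{-1}$. As $-\imath\widehat{K}_t$ is a polynomial in the $\gamma_\alpha$ with real coefficients, the new generator is $g(-\imath\widehat{K}_t)g^{-1}$.
\hfill $\Box$

\section{Disordered mass configurations without defects}
\label{sec-texture}

Let $L\geq 2R$ be a multiple of $R$. For each colour $a\in\{0,\ldots,d\}$, the hyperplanes $x_i\in\frac{aR}{d+1}+R\ZM$ cut the torus $\RM^d/L\ZM^d$ into open cubes of side $R$. Let $j$ label the cubes of all colours, and let $b_j(x)$ be the distance from $x$ to the complement of cube $j$, divided by $R$. A point lies in at most one cube of each colour. Each of its $d$ coordinates is closer than $\frac{R}{2d+2}$ to the hyperplanes of at most one colour. As there are $d+1$ colours,
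\begin{equation}
\label{eq-cover}
\max_j\,b_j(x)\;\geq\;\frac{1}{2d+2}\qquad\mbox{for all }x\;.
\end{equation}
The ancillas of a cube are attached to a lattice site near its centre.

For a collection $u=(u_j)$ of vectors in the unit ball of $\RM^l$, set
$$
\mu_u(x)\;=\;\sum_jb_j(x)\,u_j\;,
\qquad
n_u(x)\;=\;\chi(|\mu_u(x)|)\,\mu_u(x)\;.
$$
Here $\chi$ is a smooth function which is constant near $0$ and equal to $1/s$ for $s\geq\delta$. The number $\delta\leq\frac{1}{4d+4}$ is fixed below and depends only on $d$ and $l$. Call $u$ {\it regular} if $|\mu_u(x)|\geq\delta$ for all $x$, so that $n_u$ takes values in $\SM^{l-1}$. For every $u$, the field $n_u$ is bounded, smooth in $u$ and ${\rm O}(l)$-covariant. Its value at $x$ depends only on the cubes containing $x$, and
\begin{equation}
\label{eq-lip}
|n_u(x)-n_u(x')|\;\leq\;\frac{C}{R}\;|x-x'|\;,
\end{equation}
with $C$ independent of $R$.

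\vspace{.2cm}

If only the symmetry $n\mapsto-n$ has to be restored, qubits are sufficient. Let $l\geq d+1$, choose orthonormal vectors $e_0,\ldots,e_d$ and set
\begin{equation}
\label{eq-qubit}
u_j\;=\;y_j\,e_{a(j)}\;,\qquad y_j\in\{\pm1\}\;,
\end{equation}
where $a(j)$ is the colour of $j$. By \eqref{eq-cover} all these configurations are regular.

For a continuous symmetry one has to use rotors and to suppress the irregular configurations. By a {\it circuit} we mean a product of a bounded number of layers $e^{X}$. Here $X$ is a sum of commuting, uniformly bounded, real skew-symmetric operators, each of which acts on the rotors of the cubes meeting one given cube. Conjugation by a circuit enlarges supports by a bounded amount, and so preserves quasi-locality.

\begin{proposi}
\label{prop-texture}
Let $l\geq d+1$ and let each cube carry a rotor $v_j\in\SM^{l-1}$. For $\delta$ small enough, depending only on $d$ and $l$, the following holds.

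\vspace{.1cm}

\noindent {\rm (i)} There is a circuit $\Vv$ with ${\rm O}(l)$-invariant generators such that the invariant wave function $\Phi=\Vv 1$ vanishes unless $v$ is regular.

\vspace{.1cm}

\noindent {\rm (ii)} Let $l\geq d+2$, fix $e\in\SM^{l-1}$, and let each cube carry a second rotor $w_j\in\SM^{l-1}$. Let $u_t(v,w)$, $t\in[0,d+2]$, be the polygonal path which starts at the constant configuration $e$, runs straight to $w$, and then moves $w_j$ straight to $v_j$, one colour after the other. There is a circuit $\Vv'$, acting on the variables $w$ at fixed $v$, such that $u_t(v,w)$ is regular for all $t$ wherever $\Vv'\Vv1$ does not vanish.
\end{proposi}

\noindent {\bf Proof.} Arrange the rotors in layers, first the $v_j$ by colour and then the $w_j$ by colour, and write $y_i$ for any of them. Let ${\cal N}_i$ be the set of rotors of earlier layers whose cubes meet the cube of $i$. Its size is bounded in terms of $d$. For a set $S$ of rotors, let ${\rm Gr}(S)\in[0,1]$ be the Gram determinant of their values, with ${\rm Gr}(\emptyset)=1$. Put $D(S)={\rm Gr}(S)+\epsilon^l$, where $\epsilon\leq\frac12$ is still to be chosen.

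Let $\theta:\RM\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For the rotors $v_j$ let $\zeta=1$. For the rotors $w_j$ let $\zeta:\SM^{l-1}\to[0,1]$ be a fixed smooth function, not identically zero, supported in $\{y\,|\,y\cdot e\geq\frac12\}$. Define
$$
\beta_i\;=\;\zeta(y_i)\prod_{S\subset{\cal N}_i,\;|S|<l}\theta\left(\frac{D(S\cup\{i\})}{\epsilon\,D(S)}\right)\;.
$$
If $\varrho\leq1$ is the distance from $y_i$ to the span of the vectors in $S$, then ${\rm Gr}(S\cup\{i\})=\varrho^2\,{\rm Gr}(S)$, and so $D(S\cup\{i\})\geq\varrho^2D(S)$. Hence the product equals $1$ unless $y_i$ lies within $\sqrt{2\epsilon}$ of one of a bounded number of proper subspaces. For $\epsilon$ small, depending only on $d$ and $l$, it follows that $\int\beta_i\,dy_i\geq\frac12\int\zeta$ for all values of the other rotors.

Therefore $\phi_i=\beta_i/\|\beta_i\|_{L^2(dy_i)}$ is a smooth function of all its variables, and $\cos\alpha_i=\int\phi_i\,dy_i$ defines an angle $\alpha_i\in[0,\frac{\pi}{2})$. The operator
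$$
X_i\;=\;\frac{\alpha_i}{\sin\alpha_i}\,\big(|\phi_i\rangle\langle1|-|1\rangle\langle\phi_i|\big)
$$
acts on $L^2(dy_i)$ at fixed values of the rotors in ${\cal N}_i$. It is real, skew-symmetric and bounded, and it satisfies $e^{X_i}1=\phi_i$. The $X_i$ of one layer commute, and those belonging to the $v_j$ are ${\rm O}(l)$-invariant. Applying the layers in order defines $\Vv$ and $\Vv'$, and the resulting wave function is $\prod_i\phi_i$.

Suppose that this product does not vanish. Let $S$ be a set of at most $l$ rotors whose cubes have a common point. They belong to distinct layers. Adding them one at a time in the order of the layers gives $D(S)\geq\epsilon^{l-1}$, so that ${\rm Gr}(S)\geq\epsilon^l$. Consequently the smallest eigenvalue of their Gram matrix is at least $\epsilon^l\,l^{1-l}$.

Now $\mu_v(x)$ is a linear combination of at most $d+1$ such vectors. For $t\geq1$, the vector $\mu_{u_t}(x)$ is a linear combination of at most $d+2$ of them. By \eqref{eq-cover} one of the coefficients is at least $\frac{1}{4d+4}$, which gives a lower bound $\delta$ on the norm in both cases. For $t\leq1$ all vectors of $u_t$ have scalar product at least $\frac12$ with $e$, and \eqref{eq-cover} gives $e\cdot\mu_{u_t}(x)\geq\frac{1}{4d+4}$.
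\hfill $\Box$

\section{Proof of the collapse of the integer indices}
\label{sec-collapse}

In class AIII one may multiply $T$ by the symmetry $\imath\in\FM$, and therefore assume $\tau^2=-\one$. Write $N=2\nu$.

\begin{proposi}
\label{prop-clifford}
For each entry of the table in Theorem~\ref{theo-collapse} there are $l\geq d+1$ mutually anticommuting unitary $\nu\times\nu$ matrices $\Gamma_1,\ldots,\Gamma_l$ over $\FM$ which are hermitian if $\tau^2=-\one$ and anti-hermitian if $\tau^2=\one$, and whose real span is invariant under conjugation by the units of $\FM$.
\end{proposi}

\noindent {\bf Proof.} For AIII, tensor products of Pauli matrices give $l=2s+1$ for $\nu=2^s$. For BDI, left multiplication by the imaginary units of the quaternions and of the octonions gives $(\nu,l)=(4,3)$ and $(8,7)$. For CII, the three imaginary units of $\HM$ give $(1,3)$.

Let $\varepsilon$ be the real matrix $\imath\sigma_2$. From an anti-hermitian system $(\Gamma_a)$ one obtains the hermitian system $\sigma_1\otimes\one$, $\sigma_3\otimes\one$, $\varepsilon\otimes\Gamma_a$. This gives $(8,5)$ and $(16,9)$ for DIII, and $(2,5)$ for CI. Finally, one can pass from $(\nu,l)$ to $(2\nu,l+1)$ by taking $\sigma_3\otimes\Gamma_a$ together with $\sigma_1\otimes\one$ in the hermitian case, or with $\varepsilon\otimes\one$ in the anti-hermitian case. Doing so three times gives $(8,6)$ for CII and $(16,8)$ for CI.

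For $\FM=\HM$, three of the matrices are the products of one real matrix with the three imaginary units, and the others are real. Their span is therefore invariant. For the commutative $\FM$ there is nothing to check.
\hfill $\Box$

\vspace{.2cm}

\noindent {\bf Proof} of Theorem~\ref{theo-collapse}. Consider first $\nu$ copies, and write again $A$ and $A_0$ for $A\otimes\one_\nu$ and $A_0\otimes\one_\nu$. For $n\in\RM^l$ define on $\RM^m\otimes\RM^\nu$
$$
M(n)\;=\;\tau\,\sum_{a=1}^ln_a\Gamma_a\;,
$$
where the entries of $\Gamma_a$ act on $\RM^m$. This matrix is real and skew-symmetric with $M(n)^2=-|n|^2$. It anticommutes with all blocks $A(x,x')$ and $A_0(x,x)$, because $\tau$ does and $\FM$ commutes with them. For a field $n:\Lambda\to\RM^l$ let $M_n$ be the multiplication by $M(n(x))$. Then
$$
g\,\widehat{M}_n\,g^{-1}\;=\;\widehat{M}_{\rho(g)n}\;,\qquad g\in G\;,
$$
for a representation $\rho:G\to{\rm O}(l)$. As $\tau$ commutes with $M(n)$, one has $\rho(T)=-\one$. For $\FM=\RM$ or $\CM$, the representation $\rho$ is trivial on the unitary symmetries.

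In these last two cases attach one qubit to each cube, define $u$ by \eqref{eq-qubit}, and set $\Vv=\one$ and $\Phi=1$. For $\FM=\HM$ attach one rotor to each cube, set $u=v$, and take $\Vv$ and $\Phi$ from Proposition~\ref{prop-texture}(i). In all cases $G$ acts on $\Ff$-valued functions by $(gF)(u)=gF(\rho(g)^{-1}u)$. This action is on-site, and it commutes with the $P_j$ and with the real skew-symmetric generators of $\Vv$.

\vspace{.1cm}

For $n=n_u$ consider the path from $A$ to $A_0$ given by
$$
A_t^n\;=\;
\left\{
\begin{array}{ll}
\cos (t)\,A\,+\,\sin (t)\,M_n\;, & \;0\leq t\leq\frac{\pi}{2}\;,\\[.1cm]
\sin (t)\,M_n\,-\,\cos (t)\,A_0\;, & \;\frac{\pi}{2}\leq t\leq\pi\;.
\end{array}
\right.
$$
It is a path of local families. One has $A_0M_n+M_nA_0=0$ and
$$
(AM_n+M_nA)(x,x')\;=\;A(x,x')\,M\big(n(x')-n(x)\big)\;.
$$
By \eqref{eq-lip} and the Schur test, the norm of this operator is at most $C/R$. Hence $-(A^n_t)^2\geq\min(c,1)^2-C/R$ for regular $u$. Fix $R$ so large that this is at least $(c')^2$, where $c'=\frac12\min(c,1)$.

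Let $U^n_t$ be the transport \eqref{eq-kato} along this path. By Proposition~\ref{prop-transport}(ii),
\begin{equation}
\label{eq-cov}
g\,U_t^n\,g^{-1}\;=\;U_t^{\rho(g)n}\;,\qquad g\in G\;.
\end{equation}
Let $\Omega$ and $\Omega_0$ be the ground states of $\widehat{A}$ and $\widehat{A}_0$. They are non-degenerate and $T$ is anti-linear, so their phases can be chosen such that $T\Omega=\Omega$ and $T\Omega_0=\Omega_0$. For regular $u$, Proposition~\ref{prop-transport}(i) shows that $U^n_\pi\Omega=z(n)\,\Omega_0$ with $|z(n)|=1$. Applying $T$ and using \eqref{eq-cov} gives
\begin{equation}
\label{eq-cancel}
z(-n)\;=\;\overline{z(n)}\;.
\end{equation}

Now take all $2\nu$ copies. Their Fock space is the tensor product of two Fock spaces of $\nu$ copies, and even operators act factorwise. Let $\Ww_t$ be the unitary whose fibre over $u$ is
$$
U_t^{\,n_u}\otimes U_t^{-n_u}\;.
$$
It is the transport along $A_t^{n}\oplus A_t^{-n}$, and it commutes with $G$ by \eqref{eq-cov}. By \eqref{eq-cancel} the phases of the two factors cancel for every regular $u$. As $\Phi$ is supported on such configurations,
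$$
\Ww_\pi\,(\Phi\otimes\Omega\otimes\Omega)\;=\;\Phi\otimes\Omega_0\otimes\Omega_0\;.
$$
Let $\Uu_s$ be the evolution which runs successively through the layers of $\Vv$, through $\Ww_t$, and through the layers of $\Vv^*$. It is $G$-invariant, of bounded duration, and has a quasi-local generator. Its endpoint $\Uu=\Vv^*\Ww_\pi\Vv$ maps the ground state $1\otimes\Omega\otimes\Omega$ of $H_N(A)$ to the ground state $1\otimes\Omega_0\otimes\Omega_0$ of $H_N(A_0)$.

The Hamiltonians $\Uu_sH_N(A)\,\Uu_s^*$ are $G$-invariant and have constant spectrum. They are quasi-local by Proposition~\ref{prop-local}(iii), because $\Vv$ commutes with the fermions and each $\Vv P_j\Vv^*$ acts on ancillas near $j$ only. Finally, $\Uu H_N(A)\,\Uu^*$ and $H_N(A_0)$ have the same non-degenerate ground state, and both have a gap of at least $\min(c,1)$. The same is then true on the segment joining them.
\hfill $\Box$

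\vspace{.2cm}

The first half of this construction says something on its own. In class DIII and $d=3$, the transport of only eight copies maps $1\otimes\Omega$ to $z(n_u)\otimes\Omega_0$. Eight copies are thus equivalent to a time-reversal symmetric state of the qubits alone, in agreement with the prediction of \cite{WS,MFCV} that they form a bosonic phase.

\section{Proof of the existence of chiral lattice fermions}
\label{sec-chiral}

The mass terms are now pairing terms. Identify $\RM^6$ with $\CM^3$ and set
$$
Y(n)\;=\;
\begin{pmatrix}
0 & n_1 & n_2 & n_3\\
-n_1 & 0 & \overline{n}_3 & -\overline{n}_2\\
-n_2 & -\overline{n}_3 & 0 & \overline{n}_1\\
-n_3 & \overline{n}_2 & -\overline{n}_1 & 0
\end{pmatrix}
\;.
$$
Then $Y(n)Y(n)^*=|n|^2$. These are exactly the skew-symmetric matrices with $\overline{Y}_{ab}=\frac12\sum_{c,d}\epsilon_{abcd}Y_{cd}$, a condition that is preserved by $Y\mapsto gYg^t$ for $g\in\SU(4)$. Thus $gY(n)g^t=Y(\rho(g)n)$ defines the homomorphism $\rho:\SU(4)\to{\rm SO}(6)$. With $\varepsilon=\imath\sigma_2$ as above, the matrix $\Sigma(n)=Y(n)\otimes\varepsilon$ on $\CM^4\otimes\CM^2$ is symmetric, and it is unitary if $|n|=1$.

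\vspace{.2cm}

Consider first one octet of flavours, with one-particle space $\ell^2(\Lambda)\otimes\CM^2\otimes(\CM^4\otimes\CM^2)$. Let $\eta$ be a real, even, smooth function of the momentum which vanishes for $|k|\leq\frac12$ and equals $1$ for $|k|\geq1$. The corresponding convolution operator is real, symmetric and local. For a field $n:\Lambda\to\RM^6$ let $\Sigma_n$ be the multiplication by $\Sigma(n(x))$, and put
$$
S_n\;=\;\eta\,\Sigma_n\,\eta\;.
$$
This operator is symmetric and commutes with the spin matrix $I$. It is therefore odd symmetric, and $S_nI$ is skew-symmetric \cite[Proposition~1]{SB}. It can thus serve as a pair potential:
$$
H_n\;=\;\psi^*h\,\psi\;+\;\tfrac12\sum_{\alpha,\beta}\Big((S_nI)_{\alpha\beta}\,\psi^*_\alpha\psi^*_\beta\,+\,\mbox{h.c.}\Big)\;.
$$
Up to a constant that does not depend on $n$, this is of the form $\widehat{A}$ with $A$ local. Let $V_0$ be the space of modes with $|k|\leq\frac12$ and $V_1$ its orthogonal complement. Because of the factors $\eta$, this splitting reduces $H_n$ for every $n$, and on $V_0$ only the term $h$ remains.

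\begin{proposi}
\label{prop-mirror}
There is $c'>0$ such that, for $R$ large enough and every field $n:\Lambda\to\SM^5$ satisfying \eqref{eq-lip}, the restriction of $H_n$ to the modes of $V_1$ has a non-degenerate ground state $\Omega_n$ and a gap of at least $c'$.
\end{proposi}

\noindent {\bf Proof.} The excitation energies are the moduli of the eigenvalues of the Bogoliubov--de Gennes operator. The odd symmetry of $h$ reads $I\overline{h}I^*=h$, so that
$$
\begin{pmatrix}\one&0\\0&I\end{pmatrix}
\begin{pmatrix}h&S_nI\\(S_nI)^*&-\overline{h}\end{pmatrix}
\begin{pmatrix}\one&0\\0&I\end{pmatrix}^*
\;=\;
\begin{pmatrix}h&S_n\\S_n^*&-h\end{pmatrix}\;.
$$
The square of the right-hand side has the diagonal entries $h^2+S_nS_n^*$ and $h^2+S_n^*S_n$, and the off-diagonal entries $[h,S_n]$ and its adjoint. By \eqref{eq-lip} and the Schur test, $[h,\Sigma_n]$ and $[\eta,\Sigma_n]$ have norm at most $C/R$. As $\Sigma_n$ is unitary and $[h,\eta]=0$, the square differs from $h^2+\eta^4$ by at most $C/R$ in norm. The function $\sum_i\sin^2(k_i)+\eta(k)^4$ is bounded below by a positive constant on $|k|\geq\frac12$, and the claim follows.
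\hfill $\Box$

\vspace{.2cm}

\noindent {\bf Proof} of Theorem~\ref{theo-chiral}. Fix $R$ as in Proposition~\ref{prop-mirror}. For $g\in\SU(4)$ and $a\in\SU(2)$ let $\pi(g,a)$ be the second quantization of $g\otimes a$ on one octet. Since $a\varepsilon a^t=\varepsilon$,
\begin{equation}
\label{eq-Hcov}
\pi(g,a)\,H_n\,\pi(g,a)^*\;=\;H_{\rho(g)n}\;.
\end{equation}
Let $\Theta$ be the anti-unitary second quantization of $I\Cc$, where $\Cc$ is the complex conjugation in the position, spin and flavour basis. It respects the splitting $V_0\oplus V_1$ and satisfies
$$
\Theta\,\pi(g,a)\,\Theta^{-1}\;=\;\pi(\overline{g},\overline{a})\;,
\qquad
\Theta\,\psi^*h\,\psi\,\Theta^{-1}\;=\;\psi^*h\,\psi\;.
$$
The second identity is again the odd symmetry of $h$. It shows that $\Theta$ conjugates the flavour representation without changing the handedness.

The sixteen flavours form two octets, on which $(g,a,b)\in G$ acts by $\pi(g,a)\otimes\pi(\overline{g},b)$. Give them the Hamiltonian
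$$
H^{(2)}_n\;=\;H_n\otimes\one\,+\,\one\otimes\Theta H_n\Theta^{-1}\;.
$$
For every $n$ its part on the modes with $|k|\leq\frac12$ is $H_{\rm Weyl}$. For $n$ as in Proposition~\ref{prop-mirror}, the remaining part has a gap of at least $c'$ above the normalized ground state
$$
\Psi_n\;=\;\Omega_n\otimes\Theta\,\Omega_n\;.
$$
The decisive point is that the vector $\Psi_n$ does not depend on the choice of the phase of $\Omega_n$. It is therefore exactly covariant:
\begin{equation}
\label{eq-Psicov}
(g,a,b)\,\Psi_n\;=\;\Psi_{\rho(g)n}\;.
\end{equation}
Indeed, by \eqref{eq-Hcov} the vector $\pi(g,\one)\Omega_n$ is a choice of $\Omega_{\rho(g)n}$, and $\pi(\overline{g},\one)\Theta\Omega_n=\Theta\,\pi(g,\one)\Omega_n$. This proves \eqref{eq-Psicov} for $a=b=\one$. Moreover $\Omega_n$ and $\Theta\Omega_n$ each span a one-dimensional representation of the respective $\SU(2)$, and such a representation is trivial.

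\vspace{.1cm}

Next attach the rotors $v_j,w_j\in\SM^5$ to the cubes and apply Proposition~\ref{prop-texture} with $d=3$ and $l=6$. The group $G$ acts on the $v_j$ through $\rho$ and trivially on the $w_j$. Along the path $u_t(v,w)$ the field $n_{u_t}$ moves from the constant $e$ to $n_v$. Let $\Ww$ be the full transport along the path of local families given by $H^{(2)}_{n_{u_t}}$. By Proposition~\ref{prop-transport}(ii) its fibres are of the form $U\otimes\Theta U\Theta^{-1}$. By Proposition~\ref{prop-transport}(i) it acts trivially on $\Ff_<$, for all $(v,w)$.

Wherever $\Vv'\Vv1$ does not vanish the path is regular, so that $U\Omega_e$ is a choice of $\Omega_{n_v}$. Hence the fibre of $\Ww$ maps $\Psi_e$ exactly to $\Psi_{n_v}$, a vector which does not depend on $w$. Since $\Vv'$ acts on $w$ at fixed $v$, the unitary
$$
\Uu\;=\;(\Vv')^*\,\Ww\,\Vv'\,\Vv
$$
maps $1\otimes\Psi_e\in\Hh_>$ to the vector
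$$
\Xi(v,w)\;=\;\Phi(v)\,\Psi_{n_v}\;.
$$
This vector is $G$-invariant, by \eqref{eq-Psicov}, the invariance of $\Phi$ and the covariance of $n_v$.

\vspace{.1cm}

Now consider
$$
H'\;=\;\Uu\,\Big(H^{(2)}_e+\sum_i(\one-P_i)\Big)\,\Uu^*\;,
$$
where the sum runs over all rotors. It is quasi-local by Proposition~\ref{prop-local}(iii), as in the proof of Theorem~\ref{theo-collapse}. Because $\Uu$ acts trivially on $\Ff_<$, one has $H'=H_{\rm Weyl}\otimes\one+\one\otimes H'_>$. With $E$ the ground state energy of $H'_>$ and $\Delta=\min(c',1)$,
\begin{equation}
\label{eq-gap}
H'_>\,\Xi\;=\;E\,\Xi\;,
\qquad
H'_>-E\;\geq\;\Delta\,\big(\one-|\Xi\rangle\langle\Xi|\big)\;.
\end{equation}
The operator $H'$ need not be $G$-invariant, so let us average it w.r.t. the Haar measure:
$$
H\;=\;\int_Gdg\;\,g\,H'\,g^{-1}\;.
$$
Since $G$ acts on-site, averaging increases neither norms nor supports, and $H$ is quasi-local. The action of $G$ respects the factorization $\Ff_<\otimes\Hh_>$ and commutes with $H_{\rm Weyl}$. Hence $H=H_{\rm Weyl}\otimes\one+\one\otimes H_>$, where $H_>$ is the average of $H'_>$. Finally, $\Xi$ is $G$-invariant, so both relations in \eqref{eq-gap} survive the averaging and hold for $H_>$.
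\hfill $\Box$

\vspace{.2cm}

The cancellation of anomalies enters this proof only through \eqref{eq-Psicov}. For a single octet, which is anomalous under $\SU(4)$, the ground states $\Omega_n$ are covariant only up to a phase, and the argument produces no invariant vector $\Xi$.

\begin{thebibliography}{MFCV}

\bibitem[AS]{AS} M.~F.~Atiyah, I.~M.~Singer, {\sl Index theory for skew-adjoint Fredholm operators}, Publ. Math. IHES {\bf 37}, 5--26 (1969).

\bibitem[BBR]{BBR} S.~Bachmann, A.~Bols, M.~Rahnama, {\sl Many-body Fu-Kane-Mele index}, preprint (2024).

\bibitem[CLV]{CLV} X.~Chen, Y.-M.~Lu, A.~Vishwanath, {\sl Symmetry-protected topological phases from decorated domain walls}, Nature Commun. {\bf 5}, 3507 (2014).

\bibitem[EP]{EP} E.~Eichten, J.~Preskill, {\sl Chiral gauge theories on the lattice}, Nucl. Phys. B {\bf 268}, 179--208 (1986).

\bibitem[FCV]{FCV} L.~Fidkowski, X.~Chen, A.~Vishwanath, {\sl Non-Abelian topological order on the surface of a 3D topological superconductor from an exactly solved model}, Phys. Rev. X {\bf 3}, 041016 (2013).

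\bibitem[FK]{FK} L.~Fidkowski, A.~Kitaev, {\sl Effects of interactions on the topological classification of free fermion systems}, Phys. Rev. B {\bf 81}, 134509 (2010).

\bibitem[FH]{FH} D.~S.~Freed, M.~J.~Hopkins, {\sl Reflection positivity and invertible topological phases}, Geom. Topol. {\bf 25}, 1165--1330 (2021).

\bibitem[GPR]{GPR} M.~Golterman, D.~Petcher, E.~Rivas, {\sl Absence of chiral fermions in the Eichten-Preskill model}, Nucl. Phys. B {\bf 395}, 596--622 (1993).

\bibitem[GS]{GS} J.~Gro{\ss}mann, H.~Schulz-Baldes, {\sl Index pairings in presence of symmetries with applications to topological insulators}, Commun. Math. Phys. {\bf 343}, 477--513 (2016).

\bibitem[Kat]{Kat} T.~Kato, {\sl On the adiabatic theorem of quantum mechanics}, J. Phys. Soc. Japan {\bf 5}, 435--439 (1950).

\bibitem[Ki1]{Kit} A.~Kitaev, {\sl Periodic table for topological insulators and superconductors}, AIP Conf. Proc. {\bf 1134}, 22--30 (2009).

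\bibitem[Ki2]{Kit2} A.~Kitaev, {\sl Homotopy-theoretic approach to SPT phases in action: $\ZM_{16}$ classification of three-dimensional superconductors}, lecture at IPAM (2015).

\bibitem[L\"us]{Lue} M.~L\"uscher, {\sl Abelian chiral gauge theories on the lattice with exact gauge invariance}, Nucl. Phys. B {\bf 549}, 295--334 (1999).

\bibitem[MFCV]{MFCV} M.~A.~Metlitski, L.~Fidkowski, X.~Chen, A.~Vishwanath, {\sl Interaction effects on 3D topological superconductors: surface topological order from vortex condensation, the 16 fold way and fermionic Kramers doublets}, arXiv:1406.3032.

\bibitem[MFM]{MFM} T.~Morimoto, A.~Furusaki, C.~Mudry, {\sl Breakdown of the topological classification $\ZM$ for gapped phases of noninteracting fermions by quartic interactions}, Phys. Rev. B {\bf 92}, 125104 (2015).

\bibitem[NN]{NN} H.~B.~Nielsen, M.~Ninomiya, {\sl Absence of neutrinos on a lattice I}, Nucl. Phys. B {\bf 185}, 20--40 (1981).

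\bibitem[PS]{PS} J.~C.~Pati, A.~Salam, {\sl Lepton number as the fourth ``color''}, Phys. Rev. D {\bf 10}, 275--289 (1974).

\bibitem[RT]{RT} S.~S.~Razamat, D.~Tong, {\sl Gapped chiral fermions}, Phys. Rev. X {\bf 11}, 011063 (2021).

\bibitem[SRFL]{SRFL} A.~P.~Schnyder, S.~Ryu, A.~Furusaki, A.~W.~W.~Ludwig, {\sl Classification of topological insulators and superconductors in three spatial dimensions}, Phys. Rev. B {\bf 78}, 195125 (2008).

\bibitem[SB]{SB} H.~Schulz-Baldes, {\sl $\ZM_2$-indices and factorization properties of odd symmetric Fredholm operators}, arXiv:1311.0379.

\bibitem[TPF]{TPF} R.~Thorngren, J.~Preskill, L.~Fidkowski, {\sl Chiral lattice gauge theories from symmetry disentanglers}, preprint (2026).

\bibitem[WS]{WS} C.~Wang, T.~Senthil, {\sl Interacting fermionic topological insulators/superconductors in three dimensions}, Phys. Rev. B {\bf 89}, 195124 (2014).

\bibitem[WY]{WY} J.~Wang, Y.-Z.~You, {\sl Symmetric mass generation}, Symmetry {\bf 14}, 1475 (2022).

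\bibitem[Wen]{Wen} X.-G.~Wen, {\sl A lattice non-perturbative definition of an SO(10) chiral gauge theory and its induced standard model}, Chin. Phys. Lett. {\bf 30}, 111101 (2013).

\bibitem[Wit]{Wit} E.~Witten, {\sl Fermion path integrals and topological phases}, Rev. Mod. Phys. {\bf 88}, 035001 (2016).

\bibitem[YBX]{YBX} Y.-Z.~You, Y.~BenTov, C.~Xu, {\sl Interacting topological superconductors and possible origin of $16n$ chiral fermions in the Standard Model}, arXiv:1402.4151.

\bibitem[YX]{YX} Y.-Z.~You, C.~Xu, {\sl Symmetry-protected topological states of interacting fermions and bosons}, Phys. Rev. B {\bf 90}, 245120 (2014).

\end{thebibliography}

\end{document}
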